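\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ori}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Sp}{\operatorname{Sp}}
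\newcommand{\res}{\operatorname{res}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\St}{\mathrm{St}}

\title[Arithmetic local constants at $p$]{Arithmetic local constants at $p$ and the $p$-parity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $K$ a finite extension of $\Q_p$. Consider two congruent symplectic de Rham representations of $G_K$ on which the crystalline Frobenius has no fixed vector. We show that their arithmetic local constant, in the sense of Mazur and Rubin, is the ratio of their modified root numbers. There is no condition on $K$, the dimension, the Hodge--Tate weights or the inertial types, so the result applies to all abelian varieties. It follows that the $p$-parity conjecture for an abelian variety over a number field depends only on the semisimplification of its $p$-torsion. We deduce the conjecture for principally polarized abelian varieties with a rational Lagrangian subgroup of the $p$-torsion, for dihedral twists of arbitrary abelian varieties, and for all Hilbert newforms of even weights and trivial character.
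\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the conjecture of Mazur and Rubin}

The question behind this paper is how the parity of the rank of a Selmer group changes along a congruence modulo $p$. Mazur and Rubin \cite{MR} found that the change is a sum of local terms, which they called arithmetic local constants. The sign of the functional equation changes by a product of ratios of local root numbers. One expects the two expressions to match place by place, and Nekov\'a\v r \cite{Nek15} proved that they do away from $p$.

At $p$ the two sides look quite different. The arithmetic local constant is defined by the Bloch--Kato subspace, which depends on the Hodge filtration. The root number is defined by the Weil--Deligne representation, which forgets this filtration and is not preserved by congruences. We show that their discrepancy can be attached to a single $(\varphi,\Gamma)$-module, which need not be \'etale. The Hodge filtration is then free to move in a flag variety, and the discrepancy descends to an invariant of Weil--Deligne representations. There it can be computed by an induction theorem. We first state the conjecture precisely.

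\subsection{The compatibility conjecture}
Let $p$ be odd and let $E/\Q_p$ be a finite extension, with ring of integers $\CO$ and uniformizer $\varpi$. Let $K/\Q_\ell$ be finite. A \emph{symplectic lattice} is a finite free $\CO$-module $T$ with a continuous $G_K$-action and a perfect alternating equivariant pairing $T\times T\to\CO(1)$. Put $V=T[1/p]$ and $\overline T=T/\varpi$. If $\ell=p$, assume that $V$ is de Rham.

Cup product makes $H^1(K,\overline T)$ a quadratic space. The image $\CF(T)$ of the Bloch--Kato group $H^1_f(K,T)$ in it is a Lagrangian. For the Tate module of an abelian variety it is the image of the Kummer map \cite{BK}. Given a second symplectic lattice $T'$ and an equivariant isometry $\overline T\cong\overline T'$, the \emph{arithmetic local constant} is
\[\delta(T,T')=\dim \CF(T)/(\CF(T)\cap\CF(T'))\pmod 2.\]
On the other side, define the \emph{modified root number}
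\[\hat\eps(V)=(-1)^{d(V)}\eps(\WD(V))\in\{\pm1\}.\]
Here $d(V)=0$ if $\ell\neq p$. If $\ell=p$, then $d(V)$ is the sum of the positive Hodge--Tate weights of $V$, over all embeddings of $K$. This factor stands in for the archimedean root numbers, and it cancels below when $V$ and $V'$ have the same weights.

\begin{conj}[Mazur--Rubin, Nekov\'a\v r]\label{conj}
In this situation, $(-1)^{\delta(T,T')}=\hat\eps(V)/\hat\eps(V')$.
\end{conj}

To explain its role, let $F$ be a number field with $r_2$ complex places and let $V$ be a geometric representation of $G_F$ of dimension $2n$, with a symplectic pairing into $E(1)$. Following \cite{Nek07}, put
\[\chi_f(V)=\dim H^1_f(F,V)-\dim H^0(F,V),\qquad w(V)=(-1)^{nr_2}\prod_{v\nmid\infty}\hat\eps(V|_{G_{F_v}}).\]
The \emph{parity conjecture} for $V$ asserts that $(-1)^{\chi_f(V)}=w(V)$. For $V=V_pA$, with $A$ an abelian variety, this is the $p$-parity conjecture: the global root number of $A$ gives the parity of the corank of its $p^\infty$-Selmer group. If $V$ and $V'$ contain symplectic lattices with isometric reductions, then \cite[Theorem 1.4]{MR} and \cite[Theorem 1.1]{Nek13} give
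\begin{equation}\label{MRformula}
\chi_f(V)-\chi_f(V')\equiv\sum_{v\nmid\infty}\delta(T|_{G_{F_v}},T'|_{G_{F_v}})\pmod 2.
\end{equation}
So Conjecture \ref{conj} lets one carry the parity conjecture across congruences.

The case $\ell\neq p$ is \cite[Theorem 2.17]{Nek15}. For $\ell=p$, the strongest earlier results known to us are the following. Nekov\'a\v r \cite{Nek18} treated representations which become Barsotti--Tate over a tamely ramified abelian extension. Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} treated two-dimensional representations of $G_{\Q_p}$, using Kato's local $\eps$-conjecture in rank two. The constancy of the parity conjecture in families with a Lagrangian subobject at $p$ is studied in \cite{Nek07} and \cite{PX}.

\subsection{Main results and organization}
Call a Weil--Deligne representation $D$ \emph{generic} if $\mathrm{Hom}(1,D)=0$, that is, if $L(D,s)$ has no pole at $s=0$. Call $V$ generic if $\WD(V)$ is. For $\ell=p$ this means $D_{\mathrm{cris}}(V)^{\varphi=1}=0$. Representations that are pure of weight $-1$ are generic. In particular, so are Tate modules of abelian varieties and their Artin twists.

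\begin{theorem}[Section \ref{sec:end}]\label{main}
Conjecture \ref{conj} holds for $\ell=p$ whenever $V$ and $V'$ are generic.
\end{theorem}

\begin{theorem}[Section \ref{sec:global}]\label{global}
Let $V$ and $V'$ be geometric symplectic representations of $G_F$, generic at all finite places. If their semisimplified reductions are isomorphic, then the parity conjecture holds for $V$ if and only if it holds for $V'$.
\end{theorem}

\begin{cor}[Section \ref{sec:global}]\label{cases}
For every odd $p$, the parity conjecture holds for the following representations.
\begin{enumerate}[leftmargin=0.8cm]
\item Any $V$ as in Theorem \ref{global} whose semisimplified reduction has the form $\overline W\oplus\overline W^\vee(1)$. An example is $V_pA$, where $A/F$ is principally polarized and $A[p]$ has a Galois stable Lagrangian subgroup.
\item $V_pA\otimes(\rho\oplus\rho')$, where $A/F$ is any abelian variety and $\rho,\rho'$ are orthogonal Artin representations with the same semisimplified reduction. An example is a two-dimensional representation $\rho$ of a dihedral group of order $2p^k$, with $\rho'=1\oplus\det\rho$.
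\item The self-dual representation attached to a Hilbert newform with even weights $\geq2$ and trivial character, over any totally real field.
\end{enumerate}
\end{cor}

The example in (1) was proved by Coates, Fukaya, Kato and Sujatha \cite{CFKS} under hypotheses at $p$, and by \v Cesnavi\v cius \cite{Ces} for elliptic curves. The example in (2) is the original setting of \cite{MR}. T. and V. Dokchitser \cite{DD09,DD11} treated it for elliptic curves, and for abelian varieties under conditions on the reduction. Part (3) in parallel weight two is due to Nekov\'a\v r and is an input to our proof. Cases of higher weight appear in \cite{Nek13,JN,BKNO}.

Section 2 recalls orientations of quadratic spaces and the cohomology of $(\varphi,\Gamma)$-modules. The Lagrangians in a quadratic space of even dimension form two families, and $\delta(T,T')$ records whether $\CF(T)$ and $\CF(T')$ belong to the same one.

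Section 3 contains the main construction. For a symplectic $(\varphi,\Gamma)$-module $M$ over the Robba ring of $\Q_p$, we single out one of the two families in $H^1(M)$, continuously in $M$ (Theorem \ref{orientation}). Near the boundary of weight space, the Iwasawa cohomology of $M$ is a small perturbation of $M$ itself, so the Pfaffian gives it a volume form. We transport this form to the trivial character using the fact that a unit on a closed disc is almost constant. The analysis at the boundary goes back to Colmez \cite{Col}, Chenevier \cite{Che} and Kedlaya--Pottharst--Xiao \cite{KPX}. Nakamura \cite{Nak17b} used the same part of the module to define $\eps$-isomorphisms in rank two, and \cite{BKNO} used these to label the two Lagrangian lines. We need only a sign, and this is why we can work in any rank.

In Section 4 we compare the Bloch--Kato subspace with the chosen family and define a sign $\kappa(M)$, the defect. Theorem \ref{main} is reduced to the equality $\kappa=1$. In Section 5 we show that $\kappa(M)$ depends only on the Weil--Deligne representation of $M$, and reduce to Artin representations. In Section 6 we reduce further to induced characters and treat them with global CM forms. Deducing a local identity from a global one in this way follows \cite{Del} and \cite{DD11}. Section 7 contains the global applications.

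\begin{remark}
We do not treat $p=2$ or non-generic representations. We also do not prove the parity conjecture in general: Theorem \ref{global} only turns it into a statement about residual representations.
\end{remark}

\subsection{Example of the Tate curve}\label{tate}
The following instance of the conjecture can be checked by hand, and it will be used in the proof. Let $K=\Q_p$ and let $T$ be the Tate module of the Tate curve with parameter $p^p$. Let $\alpha\neq1$ be an unramified character with values in $1+p\Z_p$, and put $T'=\Z_p(\alpha^{-1})(1)\oplus\Z_p(\alpha)$. Both are generic, and both reduce to $\mu_p\oplus\Z/p$.

The group $H^1(\Q_p,\overline T)$ is the sum of the planes $H^1(\Q_p,\mu_p)$ and $H^1(\Q_p,\Z/p)$. By Tate's uniformization, $\CF(T)$ is the first plane. The group $H^1_f$ of the first summand of $T'$ is its whole $H^1$, which is free of rank one. So $\CF(T')$ meets the first plane in a line, and $\delta(T,T')=1$. On the other side, $d(V)=d(V')=1$, while the root numbers are $-1$ and $+1$. We write $\St$ for the Weil--Deligne representation of $V$.

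\section*{Notations and conventions}
\begin{itemize}[leftmargin=0.7cm]
\item The prime $p$ is odd. We fix an isomorphism $\C\cong\overline\Q_p$, and enlarge $E$ whenever needed.
\item Uniformizers correspond to geometric Frobenius elements. The representation $\Q_p(1)$ has Hodge--Tate weight $1$ and Weil--Deligne representation $|\cdot|$.
\item For a Galois representation, Weil--Deligne representation or $(\varphi,\Gamma)$-module $W$, we put $W^*=W^\vee(1)$ and $\Hyp(W)=W\oplus W^*$. The word \emph{symplectic} refers to a perfect alternating pairing into the Tate twist. An Artin representation with such a pairing into the trivial representation is called \emph{quaternionic}.
\item Local constants are those of \cite{Del}, for the self-dual measure. For symplectic $D$, the sign $\eps(D)$ does not depend on the additive character, and $\eps(\Hyp(W))=(\det W)(-1)$.
\item For units $f,g$ on a reduced affinoid, $f\approx g$ means that $|f/g-1|<1$ at every point. We use the same notation for generators of a line bundle.
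\item All radii lie in $p^{\Q}$.
\end{itemize}

\section{Quadratic spaces and $(\varphi,\Gamma)$-modules}

\subsection{Orientations}
Let $H$ be a vector bundle of rank $2n$ with a perfect symmetric form $b$, over a base on which $2$ is invertible. Write $\det b$ for the induced form on $\det H$.

\begin{defn}
An \emph{orientation} of $H$ is a generator $v$ of $\det H$ with $(\det b)(v,v)=(-1)^n$. The orientations form an \'etale double cover $\Or(H)$ of the base.
\end{defn}

A Lagrangian subbundle $L$ defines the orientation
\[o(L)=l_1\wedge l_1'\wedge\dots\wedge l_n\wedge l_n',\]
where $(l_i)$ is a local basis of $L$ and $b(l_i,l_j')=\delta_{ij}$. We put $[L:v]=o(L)/v\in\{\pm1\}$. This sign is locally constant and multiplicative in orthogonal sums. Over a field one has the classical formula
\begin{equation}\label{rulings}
o(L)=(-1)^{\dim L/(L\cap L')}\,o(L').
\end{equation}
Thus $\Or(H)$ is the space of connected components of the Lagrangian Grassmannian. In particular, it is unchanged when $b$ is rescaled. For an isotropic subbundle $P$, taking inverse images of Lagrangians identifies $\Or(P^\perp/P)$ with $\Or(H)$.

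\subsection{Cohomology in families}
Let $A$ be a reduced affinoid $E$-algebra. For an interval $I\subset(0,1)$, let $\CR_A^I$ be the ring of functions on $\Sp A\times\{|X|\in I\}$, and let $\CR_A=\bigcup_r\CR_A^{[r,1)}$. We have $\varphi(1+X)=(1+X)^p$, and $\sigma_a(1+X)=(1+X)^a$ for $a\in\Gamma=\Z_p^\times$. Let $\Delta\subset\Gamma$ be the torsion subgroup and put $\gamma=\sigma_{\exp(p)}$.

A $(\varphi,\Gamma)$-module $M$ over $\CR_A$ comes from a vector bundle on some annulus $r_0\leq|X|<1$, where we take $r_0>p^{-1/(p-1)}$. We write $M^I$ for its sections over $|X|\in I$, and $M^r$ for $M^{[r,r]}$. The left inverse $\psi$ of $\varphi$ maps $M^{[r^{1/p},1)}$ to $M^{[r,1)}$ for $r\geq r_0$. Hence $M^{\psi=1}\subset M^{[r_0,1)}$.

We identify the module underlying $\CR_A(1)$ with $\CR_A$. For $x\in M$ and $y\in M^*$, put
\[\{x,y\}=\res\Big(\langle x,y\rangle\frac{dX}{1+X}\Big).\]
This can be computed on any circle where $x$ and $y$ are defined. It is $\Gamma$-invariant, and $\varphi$ and $\psi$ are adjoint for it. The complex $R\Gamma(M)$ is the Koszul complex of $\varphi-1$ and $\gamma-1$ on $M^\Delta$. A $1$-cocycle is a pair $(x_1,x_2)$ with $(\gamma-1)x_1=(\varphi-1)x_2$. We normalize the cup product $H^1(M)\times H^1(M^*)\to A$ as
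\[b\big((x_1,x_2),(y_1,y_2)\big)=\{x_2,\gamma y_1\}-\{x_1,\varphi y_2\}.\]

\begin{theorem}[{\cite[Sections 2.3, 3.1, 3.3 and 4.4]{KPX}}]\label{KPX}
Let $M$ be a $(\varphi,\Gamma)$-module over $\CR_A$.
\begin{enumerate}[leftmargin=0.8cm]
\item For $r$ close to $1$, the operator $\gamma-1$ is bijective on $(M^{[r,1)})^{\Delta,\psi=0}$.
\item The $A$-module $M^\Delta/(\psi-1)$ is finite, its $\gamma$-coinvariants are $H^2(M)$, and there is an exact sequence
\[0\to M^{\Delta,\psi=1}/(\gamma-1)\to H^1(M)\to (M^\Delta/(\psi-1))^{\gamma=1}\to0.\]
The first map sends $x$ to $[x]=((\gamma-1)^{-1}x^\circ,x)$, where $x^\circ=(\varphi-1)x$.
\item The complex $R\Gamma(M)$ is perfect, has Euler characteristic $-\operatorname{rank}M$, and commutes with base change. Cup product identifies $R\Gamma(M^*)$ with $R\Gamma(M)^\vee[-2]$.
\item For a family $V_A$ of representations of $G_{\Q_p}$, one has $R\Gamma(\Q_p,V_A)\cong R\Gamma(D_{\mathrm{rig}}(V_A))$, compatibly with base change and cup products.
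\end{enumerate}
\end{theorem}

We say that a symplectic $M$ of rank $2n$ is \emph{unobstructed} if $H^0(M_a)=0$ for all $a\in\Sp A$. By (3), $H^1(M)$ is then a quadratic bundle of rank $2n$, compatible with base change.

\begin{lemma}\label{cup}
For $x\in M^{\Delta,\psi=1}$ and $y\in (M^*)^{\Delta,\psi=1}$, we have
\[\{x^\circ,y^\circ\}=0,\qquad b([x],[y])=\{(\gamma-1)^{-1}x^\circ,y^\circ\}.\]
\end{lemma}
\begin{proof}
Each of $\{\varphi x,\varphi y\}$, $\{\varphi x,y\}$ and $\{x,\varphi y\}$ equals $\{x,y\}$. This gives the first formula. Since the image of $\varphi$ is orthogonal to the kernel of $\psi$, we have
\[b([x],[y])=\{x,\gamma(\gamma-1)^{-1}y^\circ\}=-\{x^\circ,\gamma(\gamma-1)^{-1}y^\circ\}.\]
The adjoint of $\gamma(\gamma-1)^{-1}$ is $-(\gamma-1)^{-1}$, which gives the second.
\end{proof}

\section{Orienting the first cohomology}

This section proves the following result.

\begin{theorem}\label{orientation}
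One can attach an orientation $\ori(M)$ of $H^1(M)$ to every unobstructed symplectic $(\varphi,\Gamma)$-module $M$ over a reduced affinoid algebra, compatibly with isometries, base change and orthogonal sums.
\end{theorem}

We will use that a vector bundle on the product of $\Sp A$ with a closed disc or annulus becomes free over a finite affinoid cover of $\Sp A$. Indeed, the fibre over a Berkovich point of $\Sp A$ has a principal ideal domain as its ring of functions. A basis on this fibre can be approximated by sections defined over a neighbourhood of the point. By compactness, these sections form a basis over a smaller neighbourhood.

\subsection{The action of $\Gamma$ on a circle}\label{circle}
Let $M$ be symplectic of rank $2n$. Fix radii $r_0<\rho'<\rho<\rho''<1$. Assume that $M^{[\rho',\rho'']}$ has a basis $e_1,\dots,e_{2n}$. We scale $e_1$ so that the matrix $(\langle e_i,e_j\rangle)$ has Pfaffian $1$, and call such a basis \emph{normalized}. The element $\sigma=\sigma_{-1}$ acts by $-1$ on the generator of $\CR_A(1)$. So the matrix $(\langle\sigma e_i,\sigma e_j\rangle)$ has Pfaffian $(-1)^n$, and this is also the determinant of the matrix of $\sigma$. Therefore
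\begin{equation}\label{pf}
\det(\langle e_i,\sigma e_j\rangle)=(-1)^n.
\end{equation}

Put $\rho_m=\rho^{1/p^m}$. For $m\geq1$, let $B_m$ and $C_m$ be the rings of functions on
\[\Sp A\times\{|z-1|\leq\rho_{m-1}\}\quad\text{and}\quad\Sp A\times\{|z-1|=\rho_{m-1}\}.\]
They carry the involution $\iota:z\mapsto z^{-1}$. Define
\[N_m=(M^{\rho_m})^{\Delta,\psi=0},\qquad j_m:M^\rho\to N_m,\quad x\mapsto\sum_{a\in\Delta}\sigma_a\big((1+X)\varphi^m(x)\big).\]

\begin{lemma}\label{boundary}
The following hold for all sufficiently large $m$.
\begin{enumerate}[leftmargin=0.8cm]
\item $N_m$ is a Banach $C_m$-module on which $z$ acts by $\gamma$. It is free on the elements $j_m(e_i)$.
\item There is a unique pairing $h:N_m\times N_m\to C_m$, linear in the first variable and $\iota$-semilinear in the second, such that
\[\{fx,y\}=\res\big(f\,h(x,y)\,dz/z\big)\qquad\text{for all }f\in C_m.\]
Moreover, $\det\big(h(j_me_i,j_me_j)\big)\approx(-1)^n$.
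\item For a given second normalized basis $(e_i')$, we have $\bigwedge_ij_m(e_i')\approx\bigwedge_ij_m(e_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\gamma_m=\gamma^{p^{m-1}}$ and $\exp(p^m)=1+p^mu_m$, so that $u_m\to1$. Then
\[(\gamma_m-1)j_m=j_m\tau_m,\qquad\text{where }\tau_m=(1+X)^{u_m}\gamma_m-1.\]
For $r\in\{\rho',\rho,\rho''\}$, give $M^r$ the Gauss norm in the basis $(e_i)$. The operator $\gamma_m$ tends to $1$ in norm on $\CR_A^r$, and $\gamma_me_i\to e_i$. So $\gamma_m\to1$ and $\tau_m\to X$ in operator norm on $M^r$. Multiplication by $X$ scales the norm by $r$. Hence, for large $m$, the operator $\tau_m$ is invertible on each $M^r$ and on $M^{[\rho',\rho'']}$, and
\begin{equation}\label{estimate}
\|\tau_m^k-X^k\|_r\leq\theta_mr^k\quad(k\in\Z),\qquad\text{with }\theta_m\to0.
\end{equation}

Let $S$ be the ring $\CR_A^\rho$, written in a variable $Y$. By \eqref{estimate}, $f(\tau_m)$ is defined for $f\in S$, and $\|f(\tau_m)-f(X)\|\leq\theta_m\|f\|$. Thus the map
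\[S^{2n}\to M^\rho,\qquad (f_i)\mapsto\sum f_i(\tau_m)e_i\]
converges to the isomorphism $(f_i)\mapsto\sum f_i(X)e_i$, and is bijective for large $m$. Setting $Y=z^{p^{m-1}}-1$, we have
\[C_m=\bigoplus_{0\leq k<p^{m-1}}z^kS,\qquad N_m=\bigoplus_{0\leq k<p^{m-1}}\gamma^kj_m(M^\rho).\]
The second equality holds because $(M^{\rho_m})^{\psi=0}$ is the direct sum of the $(1+X)^a\varphi^m(M^\rho)$ for $a\in(\Z/p^m)^\times$. This proves (1). It also shows that the matrix expressing the $j_m(e_i')$ in terms of the $j_m(e_i)$ has entries in $S$, and converges to the matrix expressing the $e_i'$ in terms of the $e_i$. The latter has determinant $1$, which proves (3).

For (2), note that $(1+X)^a\varphi^m(M^\rho)$ and $(1+X)^{a'}\varphi^m(M^\rho)$ are orthogonal unless $a+a'\equiv0\pmod{p^m}$. Hence
\[\{j_mx,j_my\}=(p-1)\{x,\sigma y\},\qquad\{\gamma^kj_mx,j_my\}=0\quad(0<k<p^{m-1}).\]
Similarly, for $f\in S$, the residue of $z^kf\,dz/z$ equals that of $f\,dY/(1+Y)$ if $k=0$, and vanishes if $0<k<p^{m-1}$. So the required identity for $x=j_me_i$ and $y=j_me_j$ is satisfied by
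\[h_{ij}=(p-1)(1+Y)\sum_{k\in\Z}\{\tau_m^{-k-1}e_i,\sigma e_j\}\,Y^k.\]
The $k$-th coefficient is $O(r^{-k})$ for both $r=\rho'$ and $r=\rho''$, so $h_{ij}\in S$. We have $\{fx,y\}=\{x,\iota(f)y\}$ for $f$ in the dense subring $A[z^{\pm1},(z-1)^{-1}]$, and hence for all $f\in C_m$. So the $h_{ij}$ extend to the desired pairing, which is clearly unique. Finally, \eqref{estimate} shows that $h_{ij}$ converges in $S$ to the function $(p-1)\langle e_i,\sigma e_j\rangle$. Now use \eqref{pf} and $(p-1)^{2n}\approx1$.
\end{proof}

\subsection{The cyclotomic deformation}
Let $\bM$ be the base change of $M$ to $B_m$, with the action of $\gamma$ replaced by $\tilde\gamma=z^{-1}\gamma$. The actions of $\varphi$ and $\Delta$ are unchanged. Let $\bM_C$ be its restriction to $C_m$. The pairing $\langle x,\iota y\rangle$ identifies $\bM^*$ with $\iota^*\bM$. So cup product defines an $\iota$-sesquilinear form $b$ on $H^1(\bM)$ and on $H^1(\bM_C)$. The following is a version of Colmez's reciprocity law \cite{Col}.

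\begin{prop}\label{reciprocity}
For large $m$, the fibres of $\bM_C$ have no $H^0$ or $H^2$, and $\varphi-1$ induces an isometry
\[\Theta:(H^1(\bM_C),b)\xrightarrow{\sim}(N_m,h).\]
\end{prop}
\begin{proof}
A nonzero element $x$ of $H^0$ at a point $(a,z)$ satisfies $\psi x=x$. So it is defined on the circle of radius $\rho$, and is nonzero there. It is an eigenvector of $\gamma_m-1$ with eigenvalue $z^{p^{m-1}}-1$, which has absolute value $\rho$. This is impossible once $\|\gamma_m-1\|_\rho<\rho$. By duality, $H^2$ vanishes as well. So $H^1(\bM_C)$ is projective of rank $2n$, and $b$ is perfect on it.

By Theorem \ref{KPX}(2), $\tilde\gamma-1$ is surjective on the finite module $\bM_C^\Delta/(\psi-1)$, hence bijective. Therefore
\[H^1(\bM_C)=\bM_C^{\Delta,\psi=1}/(\tilde\gamma-1).\]
For $x\in\bM_C^{\Delta,\psi=1}$, the restriction of $x^\circ$ to the circle of radius $\rho_m$ lies in $N_m\hat\otimes_AC_m$. Let $\Theta(x)$ be its image under the action map $N_m\hat\otimes_AC_m\to N_m$. This map kills the image of $\tilde\gamma-1$, so $\Theta$ is a $C_m$-linear map on $H^1(\bM_C)$.

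We claim that $b([x],[y])=h(\Theta x,\Theta y)$. By Lemma \ref{cup},
\[b([x],[y])=z\{(\gamma-z)^{-1}x^\circ,\iota y^\circ\}.\]
We compute the right side on the circle of radius $\rho_{m'}$, with $m'\gg m$. Since $\rho_{m-1}<\rho_{m'-1}$, Lemma \ref{boundary}(1) shows that
\[(\gamma-z)^{-1}=\sum_{k\geq0}(z-1)^k(\gamma-1)^{-k-1}\]
as a bounded operator on $N_{m'}\hat\otimes_AC_m$. In particular, both sides of the claim are continuous in $x$ and $y$. Expanding $x$ and $y$ as Laurent series in $z-1$, we may therefore assume that $x,y\in M^{\Delta,\psi=1}$. Put
\[a_k=\{(\gamma-1)^{-k-1}x^\circ,y^\circ\}\qquad(k\in\Z).\]
For large $m$, Theorem \ref{KPX}(1) shows that $a_k$ is the same on the circles of radii $\rho_m$ and $\rho_{m'}$. Thus $b([x],[y])=z\sum_{k\geq0}a_k(z-1)^k$, while the definition of $h$ gives $h(\Theta x,\Theta y)=z\sum_{k\in\Z}a_k(z-1)^k$. By the first formula of Lemma \ref{cup}, $a_k=0$ for $k<0$. This proves the claim.

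Since $b$ is perfect and both modules have rank $2n$, taking determinants shows that $\Theta$ is an isomorphism.
\end{proof}

\subsection{Construction of the orientation}
\begin{proof}[Proof of Theorem \ref{orientation}]
Keep the choices of Section \ref{circle} and take $m$ large. Let $\mathcal L$ be the inverse of the determinant of $R\Gamma(\bM)$. It is a line bundle on $\Sp B_m$. Working locally on $\Sp A$, we choose a generator $s$ of it.

Let $U\subset\Sp B_m$ be the open set where the fibres of $\bM$ have no $H^0$ or $H^2$. It is stable under $\iota$. It contains $\Sp C_m$, and it contains the section $z=1$ because $M$ is unobstructed. On $U$ we have $\mathcal L=\det H^1(\bM)$, so we can form the function $u=(\det b)(s,s)$. Duality gives a trivialization of $\mathcal L\otimes\iota^*\mathcal L$ on all of $\Sp B_m$, which agrees with $\det b$ on $U$ up to a locally constant sign. Each fibre of $U$ over $\Sp A$ is a disc with finitely many points removed, so it is connected. Hence on each fibre $u$ extends to a unit on the closed disc. It follows that
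\[u\approx u(1)\quad\text{on }\Sp C_m.\]

Write $\Theta(s)=\lambda\cdot\bigwedge_ij_m(e_i)$, with $\lambda\in C_m^\times$. By Lemma \ref{boundary} and Proposition \ref{reciprocity},
\[u\approx(-1)^n\lambda\,\iota(\lambda).\]
At each point of $\Sp A$, the Laurent series of $\lambda$ in $z-1$ has a unique dominant term, say of degree $k$. Since $\iota(z-1)\approx-(z-1)$, the dominant term of $\lambda\,\iota(\lambda)$ has degree $2k$. So $k=0$. Thus the constant coefficient $c\in A$ of $\lambda$ is a unit, $\lambda\approx c$, and
\[w:=(-1)^nu(1)/c^2\approx1.\]
As $p$ is odd, $w$ has a unique square root $\sqrt w\approx1$. Then
\[\ori_{\rho,m}(M)=\frac{s(1)}{c\sqrt w}\in\det H^1(M)\]
is an orientation.

Two orientations $v,v'$ with $v\approx v'$ are equal. If $s$ is multiplied by a unit $f$ of $B_m$, then $f\approx f(1)$, so $\ori_{\rho,m}(M)$ does not change. By Lemma \ref{boundary}(3), two normalized bases give the same orientation for large $m$. In particular, for fixed $\rho$ and large $m$, the orientations obtained on a finite cover of $\Sp A$ glue.

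It remains to remove the parameters. Say that a statement holds for \emph{almost all} $(\rho,m)$ if, for every $\rho$ close enough to $1$, it holds for all large $m$. The corresponding sets of pairs form a filter. Fix once and for all an ultrafilter containing it. The orientation $\ori_{\rho,m}(M)$ is defined for almost all $(\rho,m)$, and two systems of choices give the same result for almost all $(\rho,m)$. Since $H^1(M)$ has only finitely many orientations, we can define $\ori(M)$ as the limit along the ultrafilter.

The choices can be transported along an isometry or a base change. For an orthogonal sum we can concatenate the normalized bases and multiply the generators $s$. This gives the required compatibilities.
\end{proof}

\section{The defect}

\subsection{De Rham modules}\label{deRham}
We recall the facts we need. By Berger \cite{Ber}, de Rham $(\varphi,\Gamma)$-modules over $\CR_E$ are equivalent, as a tensor category, to filtered $(\varphi,N,G_{\Q_p})$-modules. No admissibility is required. So, for $E$ large, a symplectic de Rham module $M$ amounts to a symplectic Weil--Deligne representation $\WD(M)$, together with a filtration on the associated symplectic space $D_\dR$ such that $(\Fil^i)^\perp=\Fil^{-i}$. Its weights come in pairs $\{k,1-k\}$. We define genericity, $d(M)$ and $\hat\eps(M)$ as for Galois representations.

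If $M$ is generic, then it is unobstructed, and the exponential map identifies $D_\dR/\Fil^0$ with the Lagrangian $H^1_f(M)\subset H^1(M)$. For $M=D_{\mathrm{rig}}(V)$ this is $H^1_f(\Q_p,V)$. See \cite{BK} and \cite[Section 2]{Nak17a}.

Both constructions work in families. A filtered $(\varphi,N,G_{\Q_p})$-module over $A$, filtered by direct summands, defines a $(\varphi,\Gamma)$-module $M$ over $\CR_A$ \cite[Section 5.2]{EGH}. There is an $A$-linear exponential map $D_\dR/\Fil^0\to H^1(M)$ \cite[Section 2]{Nak17a}. These commute with specialization.

\begin{defn}
The \emph{defect} of a generic symplectic de Rham module $M$ over $\CR_E$ is
\[\kappa(M)=[H^1_f(M):\ori(M)]\cdot\hat\eps(M)\in\{\pm1\}.\]
For a generic symplectic de Rham representation $V$ of $G_K$, with $K/\Q_p$ finite, we put $\kappa(V)=\kappa(D_{\mathrm{rig}}(\Ind_{K/\Q_p}V))$.
\end{defn}

The defect is multiplicative in orthogonal sums.

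\subsection{Congruences}
We use the following special case of a theorem of Pa\v sk\=unas and Quast.

\begin{theorem}[\cite{PQ}]\label{PQ}
For $p$ odd, the universal framed deformation ring of any continuous representation $G_{\Q_p}\to\mathrm{GSp}_{2n}(\CO/\varpi)$ is a normal domain.
\end{theorem}

Their theorem applies because the derived group is simply connected. There is a single component because $\Q_p$ has no nontrivial $p$-th root of unity.

\begin{prop}\label{congruence}
Let $T,T'$ be as in Theorem \ref{main}. Then Conjecture \ref{conj} holds for $(T,T')$ if and only if $\kappa(V)=\kappa(V')$.
\end{prop}
\begin{proof}
Induction to $\Q_p$ preserves $\delta$, by Shapiro's lemma. It preserves $d$ and genericity, and multiplies both root numbers by the same constant. So we may assume $K=\Q_p$. Write $\ori(V)$ for $\ori(D_{\mathrm{rig}}(V))$. We must show that
\begin{equation}\label{toshow}
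[H^1_f(V):\ori(V)]\cdot[H^1_f(V'):\ori(V')]=(-1)^{\delta(T,T')}.
\end{equation}

Let $R$ be the framed deformation ring of $\overline T$ with values in $\mathrm{GSp}_{2n}$ and cyclotomic multiplier. Since $p$ is odd, a lift with arbitrary multiplier is uniquely the twist of a lift with cyclotomic multiplier by a character congruent to $1$. So the ring in Theorem \ref{PQ} is $R[[x,y]]$, and $R$ is a normal domain. The rigid generic fibre of $R$ is therefore normal and connected, and so is each of its nonempty Zariski open subsets \cite{Con}. Let $U$ be the open subset where $H^0$ vanishes. Choosing symplectic bases of $T$ and $T'$ with the same reduction, we obtain two $\CO$-points of $R$ whose generic fibres lie in $U$.

Represent the Galois cohomology of the universal lift by a complex of finite free $R$-modules
\[Q^0\xrightarrow{d^0}Q^1\xrightarrow{d^1}Q^2\]
whose differentials vanish modulo the maximal ideal. Tate duality gives a map $Q^\bullet\to(Q^\bullet)^\vee[-2]$ which is symmetric up to homotopy. Averaging it with its transpose makes it symmetric. It is an isomorphism modulo the maximal ideal, hence an isomorphism. So $Q^1$ is a quadratic $R$-module lifting $H^1(\Q_p,\overline T)$, and $\ker d^1=(\operatorname{im}d^0)^\perp$ after any base change. The cover $\Or(Q^1)$ is trivial, because $R$ is complete and $\CF(T)$ gives a point of it over the residue field.

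Over $U$, the image $P$ of $d^0$ is an isotropic subbundle, and the first cohomology is $P^\perp/P$. By Theorems \ref{KPX}(4) and \ref{orientation}, the orientations $\ori$ define a section of $\Or(P^\perp/P)=\Or(Q^1)$ over $U$. As $U$ is connected, this section comes from an orientation $v$ of $Q^1$ over $R$.

Now specialize at $T$. Let $\Lambda\subset Q^1\otimes_R\CO$ be the module of cocycles whose class lies in $H^1_f(\Q_p,T)$. It is the intersection of $Q^1\otimes_R\CO$ with the inverse image of $H^1_f(V)$, so it is a Lagrangian direct summand. Its reduction is $\CF(T)$. Hence
\[[H^1_f(V):\ori(V)]=[\Lambda:v]=[\CF(T):\bar v].\]
The same holds for $T'$, and \eqref{toshow} follows from \eqref{rulings}.
\end{proof}

\section{Descent to Weil--Deligne representations}

\subsection{Moving the Hodge filtration}

\begin{prop}\label{families}
Consider a family of symplectic filtered $(\varphi,N,G_{\Q_p})$-modules over a connected reduced $E$-variety, filtered by subbundles, all of whose fibres are generic. Let $M_y$ be the $(\varphi,\Gamma)$-module at a closed point $y$. Then $[H^1_f(M_y):\ori(M_y)]$ does not depend on $y$.

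In particular, $\kappa(M)$ depends only on $\WD(M)$ and the weights of $M$.
\end{prop}
\begin{proof}
The analytification of the base is connected, so it suffices to work over a connected affinoid. There we have an unobstructed module $M$. Its exponential map is injective on every fibre. So its image is a Lagrangian subbundle of $H^1(M)$ with fibres $H^1_f(M_y)$, and the first claim follows from Theorem \ref{orientation}. For the second, note that the filtrations of a given type on $D_\dR$ form a flag variety of the symplectic group. This variety is connected, and $\hat\eps$ is constant on it.
\end{proof}

\subsection{Characters}
For a continuous character $\xi$ of $\Q_p^\times$, let $\CR(\xi)$ be the associated module of rank one. It is de Rham exactly when $\xi=\chi x^k$ with $\chi$ smooth and $k\in\Z$. Its Weil--Deligne representation is then $\chi$ and its weight is $k$.

\begin{lemma}\label{rankone}
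The defect takes the same value on all generic de Rham modules of the form $\Hyp(\CR(\xi))$.
\end{lemma}
\begin{proof}
The space of all characters $\xi$ is a smooth surface whose components are indexed by $\xi|_\Delta$. The module $\Hyp(\CR(\xi))$ is unobstructed away from a discrete subset. On the complement, the sign
\[\mu(\xi)=\xi(-1)\cdot[H^1(\CR(\xi)):\ori(\Hyp(\CR(\xi)))]\]
is locally constant. So it depends only on $\xi|_\Delta$.

Let $\xi=\chi x^k$ with $\chi\neq1,|\cdot|$, and put $M=\Hyp(\CR(\xi))$. Its root number is $\chi(-1)$. If $k\geq1$, then $H^1_f(M)=H^1(\CR(\xi))$ and $d(M)=k$. If $k\leq0$, then $H^1_f(M)$ is the other Lagrangian line and $d(M)=1-k$. In both cases $\kappa(M)=\mu(\xi)$.

The choices $k=0$ and $k=1$ give modules with the same Weil--Deligne representation and the same weights. So $\mu(\chi)=\mu(\chi x)$ by Proposition \ref{families}. Since $x|_\Delta$ generates the character group of $\Delta$, the function $\mu$ is constant.
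\end{proof}

Let $\mu$ be this value. Multiplying $\ori(M)$ by $\mu^n$ in rank $2n$ preserves the properties in Theorem \ref{orientation}, and those are all we have used. We make this change, so that \emph{the defect is $1$ in Lemma \ref{rankone}}.

\begin{prop}\label{descent}
The defect $\kappa(M)$ depends only on $\WD(M)$.
\end{prop}
\begin{proof}
Suppose $\WD(M)\cong\WD(M')$. Fix a smooth character $\chi\neq1,|\cdot|$. Let $P$ and $P'$ be sums of modules $\Hyp(\CR(\chi x^k))$ with the same weights as $M$ and $M'$ respectively. Then $M\oplus P'$ and $M'\oplus P$ have the same Weil--Deligne representation and the same weights. So they have the same defect, and $\kappa(P)=\kappa(P')=1$.
\end{proof}

We may thus write $\kappa(D)$ for any generic symplectic Weil--Deligne representation $D$ of $\Q_p$. By Section \ref{tate}, Proposition \ref{congruence} and Lemma \ref{rankone},
\begin{equation}\label{steinberg}
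\kappa(\St)=1.
\end{equation}

\subsection{Reduction to Artin representations}

\begin{lemma}\label{moves}
Let $(D_t)$ be a family of generic symplectic Weil--Deligne representations over an open subset of the affine line. Then $\kappa(D_t)$ is constant in each of the following cases.
\begin{enumerate}[leftmargin=0.8cm]
\item The semisimplification of the underlying Weil group representation is constant.
\item $D_t=\Hyp(W_t)$, where $(W_t)$ is a family of unramified twists of a fixed representation.
\end{enumerate}
\end{lemma}
\begin{proof}
The symplectic bundle $D_\dR$ on the base is trivial, so we can equip it with a filtration. By Propositions \ref{families} and \ref{descent}, it suffices to show that $\eps(D_t)$ is constant. In case (2) it equals $(\det W_t)(-1)$. In case (1), the $\gamma$-factor $\eps(D_t,s)L(D_t^*,-s)/L(D_t,s)$ is independent of $t$, because it depends only on the semisimplified Weil group representation. Its value at $s=0$ is $\eps(D_t)$, since $D_t^*\cong D_t$ and $D_t$ is generic.
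\end{proof}

If $\tau$ is a quaternionic Artin representation of $G_{\Q_p}$, then $\tau\otimes|\cdot|^{1/2}$ is symplectic and generic. We write $\kappa(\tau)$ for its defect. Isomorphic quaternionic representations over $\overline\Q_p$ are isometric. So $\kappa$ is a homomorphism on their Grothendieck group.

\begin{prop}\label{toArtin}
If $\kappa(\tau)=1$ for all quaternionic $\tau$, then $\kappa(D)=1$ for all generic symplectic $D$.
\end{prop}
\begin{proof}
Let $u$ be the unipotent part of Frobenius on $D$. Replacing $u$ by $u^t$ gives a family as in Lemma \ref{moves}(1). So we may assume that the Weil group acts semisimply.

Let $D^0$ and $D^1$ be the isotypic parts for $1$ and $|\cdot|$. They are in duality, and genericity says that $N:D^0\to D^1$ is injective, hence bijective. Keep this component of $N$, and multiply $N$ by $t$ on all other isotypic parts. This is again a family as in Lemma \ref{moves}(1). At $t=0$ it is the orthogonal sum of $D^0\oplus D^1$ and a generic representation with $N=0$. Diagonalizing the symmetric form $\langle x,Ny\rangle$ on $D^0$ shows that the first summand is a sum of copies of $\St$. By \eqref{steinberg}, we may assume $N=0$.

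Now $D$ is an orthogonal sum of irreducible symplectic representations and of representations $\Hyp(W)$ with $W$ irreducible. Every irreducible representation of the Weil group is an unramified twist of an Artin representation. So those of the first kind have the form $\tau\otimes|\cdot|^{1/2}$. Those of the second kind can be brought to this form by Lemma \ref{moves}(2), since only finitely many unramified twists of $W$ fail to give a generic representation.
\end{proof}

\section{Triviality of the defect}

\subsection{Congruences between CM forms}
We use two theorems of Nekov\'a\v r.

\begin{theorem}\label{Nekovar}
Let $p$ be odd.
\begin{enumerate}[leftmargin=0.8cm]
\item \cite[Theorem 2.17]{Nek15} Conjecture \ref{conj} holds for $\ell\neq p$.
\item \cite{Nek13,Nek18} The parity conjecture holds for the self-dual representation attached to a Hilbert newform of parallel weight two and trivial character.
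\end{enumerate}
\end{theorem}

Let $K/\Q_p$ be finite. Let $L$ be a quadratic \'etale $K$-algebra, with involution $c$ and quadratic character $\eta$. Call a character $\chi$ of $L^\times$ \emph{admissible} if it has finite order and $\chi|_{K^\times}=\eta$. Then $\tau_\chi=\Ind_{L/K}\chi$ has dimension two and trivial determinant. If $L$ is split, this means $\chi=(\nu,\nu^{-1})$ and $\tau_\chi=\nu\oplus\nu^{-1}$. We put
\[\kappa(\chi)=\kappa(\Ind_{K/\Q_p}\tau_\chi).\]

Let $L^\circ=L^\times$ if $L$ is a field, and $L^\circ=K^\times\CO_L^\times$ if $L$ is split. The group $L^\circ/K^\times$ is compact. A \emph{CM type} of $L$ is a set $\Phi$ of $\Q_p$-algebra maps $L\to\overline\Q_p$ containing exactly one extension of each embedding of $K$. We write $x^\Phi=\prod_{\sigma\in\Phi}\sigma(x)$.

\begin{prop}\label{CM}
Let $\chi,\chi'$ be admissible and let $\Phi,\Phi'$ be CM types. Suppose that $\chi'(x)x^{\Phi'}/\chi(x)x^\Phi$ is a principal unit for every $x\in L^\circ$. Then $\kappa(\chi)=\kappa(\chi')$.
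\end{prop}
\begin{proof}
By weak approximation, choose a totally real field $F$ of odd degree with $F\otimes\Q_p=K\times\Q_p^r$. Let $v$ be the place with completion $K$. Choose a totally imaginary quadratic extension $F'/F$ with $F'_v=L$, split at the other places above $p$. Extend $\Phi$ and $\Phi'$ to CM types of $F'$.

There is a unitary Hecke character $\lambda$ of $F'$ which equals $\eta_{F'/F}$ on $\A_F^\times$, equals $\chi$ on $L^\circ$, and equals $\prod_{\sigma\in\Phi}\sigma/|\sigma|$ at infinity. Indeed, these prescriptions agree on overlaps. The group they generate meets $F'^\times$ in $F^\times$. Its image in the idele class group is closed, being compact modulo $\A_F^\times/F^\times$. So the character extends. Let $\hat\lambda$ be the $p$-adic character attached to the algebraic Hecke character $\lambda|\cdot|^{1/2}$. On $L^\circ$ it is $x\mapsto\chi(x)|x|^{1/2}x^\Phi$.

Construct $\lambda'$ from $(\chi',\Phi')$ in the same way. The reduction of $\hat\lambda'/\hat\lambda$ is trivial on $\A_F^\times$, and on $L^\circ$ by hypothesis. Divide $\lambda'$ by the Teichm\"uller lift of this reduction. This keeps the prescribed properties of $\lambda'$ and achieves $\hat\lambda'\equiv\hat\lambda$.

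The lattices $T=\Ind_{F'/F}\hat\lambda$ and $T'=\Ind_{F'/F}\hat\lambda'$ have cyclotomic determinant. So they are symplectic, and their reductions are isometric. They belong to Hilbert newforms of parallel weight two and trivial character. By Theorem \ref{Nekovar}(2) and \eqref{MRformula}, the product over all finite places of the identities in Conjecture \ref{conj} is true for $(T,T')$. The identity holds at each place prime to $p$, by Theorem \ref{Nekovar}(1). It holds at each place above $p$ other than $v$, by Lemma \ref{rankone} and Proposition \ref{congruence}. Therefore it holds at $v$.

By Proposition \ref{congruence}, the restrictions of $V$ and $V'$ to $G_K$ have the same defect. Their Weil--Deligne representations are $\Ind_{L/K}\lambda_v\otimes|\cdot|^{1/2}$ and $\Ind_{L/K}\lambda'_v\otimes|\cdot|^{1/2}$. If $L$ is a field, then $\lambda_v=\chi$ and $\lambda_v'=\chi'$, and we are done. If $L$ is split, these equalities hold up to unramified twists, and we apply Lemma \ref{moves}(2).
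\end{proof}

\subsection{The induction argument}\label{sec:end}

\begin{theorem}\label{trivial}
We have $\kappa(D)=1$ for every generic symplectic Weil--Deligne representation $D$ of $\Q_p$.
\end{theorem}
\begin{proof}
By Proposition \ref{toArtin}, it suffices to treat quaternionic Artin representations. Every quaternionic character of a finite group is an integral combination of characters induced from two-dimensional ones, each of which either has the form $\nu+\nu^{-1}$ or is a faithful irreducible character of a generalized quaternion quotient \cite[Part III, Theorem 5.1]{Mar}. So it suffices to show that $\kappa(\chi)=1$ for all $K$, $L$ and admissible $\chi$.

By Proposition \ref{CM} with $\Phi=\Phi'$, the sign $\kappa(\chi)$ depends only on the reduction of $\chi|_{L^\circ}$. Suppose that $L$ is split or unramified, so that $L^\circ/K^\times=\CO_L^\times/\CO_K^\times$. The characters of this group with values in $\overline{\mathbb F}_p^\times$ form a cyclic group. It is generated by the reduction of $\sigma/\sigma c$, for any $\sigma:L\to\overline\Q_p$. Applying Proposition \ref{CM} to two CM types which differ by exchanging $\sigma$ and $\sigma c$, we find that $\kappa(\chi)$ is independent of $\chi$. We now distinguish three cases.

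\emph{$L$ is split.} Consider the homomorphism $W\mapsto\kappa(W\oplus W^\vee)$ on the Grothendieck group of Artin representations of $G_{\Q_p}$. We have just shown that it is trivial on every $\Ind_{K/\Q_p}(\nu-1)$, for $\nu$ a character. These elements generate the virtual representations of dimension zero \cite[Proposition 1.5]{Del}. It is also trivial on $W=1$, by Lemma \ref{rankone} and our normalization. So it is trivial, which settles this case for every $K$.

\emph{$L$ is unramified.} We may take for $\chi$ the unramified quadratic character. Then $\tau_\chi=\nu\oplus\nu^{-1}$ with $\nu$ unramified of order four, and the split case applies.

\emph{$L$ is ramified.} We may assume that $\chi$ has order prime to $p$. Then $\chi^2$ is trivial on $K^\times\CO_L^\times$, which has index two in $L^\times$. Note that $\chi\circ c=\chi^{-1}$. If $\chi^2=1$, then $\tau_\chi$ is reducible, and the split case applies. Otherwise $\chi^2$ is the unramified quadratic character of $L^\times$. The unramified quadratic twist of $\tau_\chi$ is then $\Ind\chi^3=\Ind\chi^{-1}\cong\tau_\chi$. So $\tau_\chi$ is also induced from the unramified quadratic extension of $K$. The inducing character is admissible because $\det\tau_\chi=1$, and the unramified case applies.
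\end{proof}

Theorem \ref{main} follows from Theorem \ref{trivial} and Proposition \ref{congruence}.

\section{The parity conjecture}\label{sec:global}

\begin{lemma}\label{lattice}
After enlarging $E$, every symplectic Galois representation $V$ contains a symplectic lattice with semisimple reduction.
\end{lemma}
\begin{proof}
Let $\Lambda$ be maximal among the stable lattices contained in their dual $\Lambda^\sharp$. If $\varpi^a\Lambda^\sharp\subset\Lambda$ with $a\geq2$, then $\Lambda+\varpi^{a-1}\Lambda^\sharp$ is again contained in its dual. So $\varpi\Lambda^\sharp\subset\Lambda$. After adjoining $\sqrt\varpi$, the lattice $T=\Lambda+\sqrt\varpi\Lambda^\sharp$ is self-dual.

Choose a maximal flag of stable isotropic subspaces $0\subset W_1\subset\dots\subset W_k$ of $\overline T$. The quotient $W_k^\perp/W_k$ is semisimple, because each of its irreducible subrepresentations is nondegenerate and hence splits off. Complete the flag by the $W_i^\perp$. Choose a cocharacter $\nu$ of $\mathrm{Sp}(T)$, with weights in $[-k,k]$, whose reduction splits the completed flag. Conjugate the representation by $\nu(t)^{\pm1}$, where $t$ has sufficiently small positive valuation. For the right choice of sign, all off-diagonal blocks then lie in the maximal ideal. The new lattice is self-dual, and its reduction is the associated graded of the flag, which is semisimple.
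\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Choose $T$ and $T'$ as in Lemma \ref{lattice}. Their reductions are isomorphic and semisimple. They become isometric after enlarging $E$, because a nondegenerate symmetric or alternating form on a multiplicity space over $\overline{\mathbb F}_p$ is unique up to isometry. By \eqref{MRformula}, Theorem \ref{Nekovar}(1) and Theorem \ref{main},
\[(-1)^{\chi_f(V)-\chi_f(V')}=\prod_{v\nmid\infty}\hat\eps(V|_{G_{F_v}})/\hat\eps(V'|_{G_{F_v}})=w(V)/w(V').\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
Both sides of the parity conjecture are multiplicative in direct sums. So (2) follows by applying Theorem \ref{global} to $V_pA\otimes\rho$ and $V_pA\otimes\rho'$.

For (1), let $\rho$ be an Artin representation of dimension $n$ and put $W=\rho(p-1)$. Then $\Hyp(W)$ is generic at all finite places. We check the conjecture for it directly. Global duality \cite[Chapter II]{FPR} gives
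\[\chi_f(W)-\chi_f(W^*)=n[F:\Q]-\sum_{v\mid\infty}\dim W^{G_{F_v}}.\]
Hence $(-1)^{\chi_f(\Hyp(W))}=(-1)^{nr_2}\prod_{v\text{ real}}(\det\rho_v)(-1)$. On the other hand, the positive weights of $\Hyp(W)$ are even, so $w(\Hyp(W))=(-1)^{nr_2}\prod_{v\nmid\infty}(\det\rho_v)(-1)$. The two signs agree by Artin reciprocity.

By Brauer's theorem on the surjectivity of the decomposition map, there are Artin representations $\rho_1,\rho_2$ with $[\overline W]=[\bar\rho_1]-[\bar\rho_2]$. Then $V\oplus\Hyp(\rho_2(p-1))$ and $\Hyp(\rho_1(p-1))$ have the same semisimplified reduction. Now (1) follows from Theorem \ref{global}.

For (3), the representation $V$ is generic and $w(V)$ is the sign of the functional equation, by local-global compatibility. If its reduction is reducible over $\overline{\mathbb F}_p$, apply (1). Otherwise we use the usual reduction to weight two. Let $B/F$ be a quaternion algebra split at all finite places and at no more than one real place. The newform contributes to $H^i(Y,\mathcal V)$, where $Y$ is an arithmetic quotient for $B^\times/F^\times$ and $\mathcal V$ is a local system of $\CO$-lattices. Here $Y$ is a finite set and $i=0$, or $Y$ is an oriented surface and $i=1$. Take the level so small that $\mathcal V/\varpi$ is constant. The residual Hecke eigenvalues then occur in $H^i(Y,\CO/\varpi)$, which is the reduction of the free module $H^i(Y,\CO)$. So they lift to an eigensystem in $H^i(Y,\overline\Q_p)$. As the residual representation is irreducible, this eigensystem belongs to a newform of parallel weight two and trivial character. We conclude by Theorems \ref{Nekovar}(2) and \ref{global}.
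\end{proof}

\end{document}
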